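\documentclass[12pt,leqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\EL}{\widehat{\mathcal{ML}}}
\newcommand{\LO}{\mathcal{ML}_{<\pi}}
\newcommand{\HM}{\mathcal{H}(M)}
\newcommand{\GF}{\mathcal{GF}(M)}
\newcommand{\MP}{\mathcal{MP}}
\newcommand{\PM}{\mathcal{P}(M)}
\newcommand{\EP}{\widehat{\mathcal{P}}(M)}
\newcommand{\IM}{\mathring{M}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\begin{document}
\title[Properness of the bending map for all metrics]{Properness of the bending map for all hyperbolic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the bending map of a compact hyperbolizable $3$-manifold to all non-Fuchsian complete hyperbolic metrics on its interior, by treating an ending lamination as a bending lamination of infinite weight. We find the image of this map and prove that, for the strong topology, it is continuous and proper, and in fact a homeomorphism onto its image. The boundary may be compressible, and both the cusps and the ending laminations may vary. We also determine when the modular group acts properly discontinuously on the image.
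\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a compact orientable $3$-manifold with non-abelian fundamental group whose interior $\IM$ carries a complete hyperbolic metric. We write $\partial M$ for the union of the boundary components other than tori, and assume that it is not empty. A complete hyperbolic metric $\sigma$ on $\IM$ is {\em Fuchsian} if its convex core $N(\sigma)$ has empty interior. Let $\HM$ be the space of isotopy classes of non-Fuchsian complete hyperbolic metrics, with the strong (marked pointed Gromov--Hausdorff) topology, and let $\GF$ be the subspace of geometrically finite ones.

For $\sigma\in\GF$, the bending of $\partial N(\sigma)$, together with a closed leaf of weight $\pi$ for each rank one cusp, is a measured lamination $b(\sigma)\in\ML(\partial M)$. Bonahon--Otal \cite{BO} and Lecuire \cite{Le1} showed that the image $\PM$ of $b$ consists of the laminations $\theta$ such that:
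\begin{enumerate}[a)]
\item no closed leaf has weight greater than $\pi$;
\item $i(\theta,\partial E)$ is bounded away from $0$ as $E$ ranges over the essential annuli;
\item $i(\theta,\partial D)>2\pi$ whenever $D$ is an essential disc.
\end{enumerate}
Lecuire \cite{Le3,Le4} proved that $b:\GF\to\PM$ is continuous and proper for his tubular topology on $\PM$. Its injectivity is due to Dular--Schlenker \cite{DS} for convex cocompact metrics and to Dular \cite{Du2} in general. Our purpose is to remove geometric finiteness from Lecuire's properness theorem.

Let $\nu$ be a disjoint union, possibly empty, of minimal geodesic laminations on $\partial M$ which are not closed curves. Each of them fills an open subsurface with geodesic frontier. Let $S(\nu)$ be the union of these subsurfaces and $\partial S(\nu)$ its frontier, which is a multi-curve. An {\em extended lamination} is a pair $\lambda=(\mu,\nu)$, where $\mu$ is a measured lamination which satisfies a) and is disjoint from the closure of $S(\nu)$. No measure is chosen on $\nu$. We set
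$$P(\lambda)=\partial S(\nu)\cup\{\text{leaves of weight }\pi\},\qquad \Sigma(\lambda)=\partial M\setminus(P(\lambda)\cup S(\nu)).$$
For a generic arc $k$ we put $\int_kd\lambda=\infty$ if $k$ meets $\nu$, and $\int_kd\lambda=\int_kd\mu$ otherwise. The space $\EL$ of extended laminations has a metrizable topology in which $\lambda_n\to\lambda$ if and only if
\begin{enumerate}
\item[(T1)] $\liminf\int_kd\lambda_n\geq\int_kd\lambda$ for every generic arc $k$;
\item[(T2)] $\lim\int_kd\lambda_n=\int_kd\lambda$ for every generic arc $k\subset\Sigma(\lambda)$.
\end{enumerate}
On the subset where $\nu=\emptyset$, this is the tubular topology. Let $\EP$ be the set of $(\mu,\nu)\in\EL$ such that
$$\mu+\pi\,\partial S(\nu)+m\in\PM\quad\text{for some transverse measure $m$ with support }\nu .$$
For $\sigma\in\HM$ we define $\hat b(\sigma)=(\mu,\nu)$ as follows. The lamination $\nu$ is the union of the ending laminations. The measure $\mu$ is the bending measure of $\partial N(\sigma)$, plus a leaf of weight $\pi$ for each rank one cusp which is not adjacent to a degenerate end.

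\begin{theorem}\label{main}
The map $\hat b$ is continuous, its image is $\EP$, and $\hat b:\HM\to\EP$ is proper. More precisely, it is a homeomorphism.
\end{theorem}

Thus, in a strong limit, a degenerate end appears exactly where the bending becomes infinite along an irrational lamination. The bending may blow up at unrelated rates in different subsurfaces, and nothing is required of it along a curve which separates two degenerate ends.

For geometrically infinite metrics, the closest earlier results concern closed surface groups with {\em fixed} parabolic locus and ending laminations. In that setting Baba--Ohshika \cite{BaO} proved properness and found the image, and Dular \cite{Du1} proved injectivity when one end is convex cocompact and the end invariants of the other are fixed. The general case is raised in \cite{Du2}. Anderson--Lecuire \cite{AL} described the strong topology by means of conformal structures and ending laminations when $\partial M$ is incompressible. The main content of Theorem \ref{main} is the description of the image for every $M$, and the continuity and properness when the end structure varies. Injectivity is a step in our proof of properness, and we obtain it by the method of \cite{DS,Du1}.

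The group $Mod(M)$ of isotopy classes of diffeomorphisms of $M$ acts properly discontinuously on $\PM$ \cite{Le4}. On $\EP$ there are exactly two families of exceptions.

\begin{theorem}\label{mod}
The action of $Mod(M)$ on $\EP$ is properly discontinuous if and only if $M$ is neither a handlebody nor the product of a closed surface and an interval.
\end{theorem}

Section 2 contains the definitions, the results that we quote, and the inclusion $\hat b(\HM)\subset\EP$. In section 3 we identify certain algebraic limits and deduce that $\hat b$ is a bijection onto $\EP$. Section 4 contains two estimates near a degenerate end and the proof of continuity. The first estimate is a relative form of Bonahon's intersection lemma (compare \cite{Bo1,AL}). The second adapts Thurston's efficiency of pleated surfaces \cite{Th} and arguments of Minsky \cite{Mi}. Both are proved in Canary's branched cover \cite{Ca1}. In section 5 we prove properness, first near a given metric and then globally by a connectedness argument. Theorem \ref{mod} is proved in section 6.

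\section{Definitions}

\subsection{Extended laminations}

Fix a hyperbolic metric $s_0$ on $\partial M$. A geodesic arc is {\em generic} if its endpoints lie on no complete simple geodesic. By \cite{BS}, such an arc can be cut into arbitrarily short generic arcs. The topology of $\EL$ is generated by the sets
$$\Big\{\lambda:\int_kd\lambda>r\Big\}\quad\text{and}\quad\Big\{\lambda: k\subset\Sigma(\lambda),\ \int_kd\lambda<r\Big\},$$
with $k$ generic. These sets do not change under a small perturbation of $k$, so the topology is second countable. We write $|\lambda|=|\mu|\cup\nu$ and regard the leaves of $\nu$ as having weight $\infty$. Let $\LO\subset\EL$ be the set of measured laminations with no leaf of weight $\geq\pi$. It inherits the usual topology.

For a component $W$ of $S(\nu)$ we set $\nu_W=\nu\cap W$. We fix a finite system $\beta_W$ of closed geodesics in $W$ which cuts it into discs and boundary collars. Every complete geodesic which meets $W$ meets $\beta_W$.

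\begin{claim}\label{heavy}
Let $\lambda\in\EL$, and let $(\lambda_n)$ be a sequence in $\EL$ or in $\ML(\partial M)$.
\begin{enumerate}[1)]
\item If $\limsup\int_kd\lambda_n\leq\int_kd\lambda$ for all generic $k\subset\Sigma(\lambda)$, then for large $n$ no leaf of $\lambda_n$ of weight $\geq\pi$ meets $\Sigma(\lambda)$. For $\lambda_n\in\EL$ this gives $\Sigma(\lambda)\subset\Sigma(\lambda_n)$.
\item Assume that no Hausdorff limit of $(|\lambda_n|)$ crosses $\nu_W$. If $l_n$ is a leaf of $\lambda_n$ meeting $W$ and $k$ is a generic arc meeting $\nu_W$, then $\sharp(l_n\cap k)\to\infty$.
\end{enumerate}
\end{claim}

\begin{proof}
For 1), cut a filling system of non-simple closed geodesics of $\Sigma(\lambda)$ into finitely many generic arcs of $\lambda$-measure less than $\pi$. Every leaf which enters $\Sigma(\lambda)$ meets one of them.

For 2), base $l_n$ at a point of $\beta_W$. A limit of the $l_n$ meets $W$ and does not cross $\nu_W$. It therefore has a ray contained in or asymptotic to $\nu_W$, and this ray crosses $k$ infinitely often.
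\end{proof}

By 1), convergence in $\EL$ is equivalent to (T1) and (T2). Condition (T1) forces every Hausdorff limit of $(|\lambda_n|)$ to contain $|\lambda|$. Given (T2), it is enough to check (T1) on short arcs which cross $\nu$ or a leaf of weight $\pi$.

\begin{note}\label{curves}
Condition (T2) is equivalent to $i(\lambda_n,d)\to i(\mu,d)$ for all closed curves $d\subset\Sigma(\lambda)$, peripheral ones included, as one sees in Dehn--Thurston coordinates \cite{PH}. Assume that it holds, and let $p$ be a leaf of weight $\pi$. Two short arcs across $p$ are joined on each side by paths of $\lambda_n$-measure $o(1)$, so their measures differ by $o(1)$. Hence (T1) holds at $p$ as soon as $\liminf i(\lambda_n,e)\geq i(\mu,e)$ for one closed curve $e$ which crosses $p$ and no other curve of $P(\lambda)$.
\end{note}

\subsection{Properties of $\EL$}

\begin{lemma}\label{regular}
The space $\EL$ is Hausdorff and regular, hence metrizable.
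\end{lemma}

\begin{proof}
Let $\lambda$ and $\lambda'$ be limits of the same sequence. By (T1) and (T2), the leaves of weight $\geq\pi$ of $\lambda$ avoid $\Sigma(\lambda')$, and conversely. So $\Sigma(\lambda)=\Sigma(\lambda')$, and the two measures agree there. The supports lie in a common Hausdorff limit, so $\nu$ and $\nu'$ do not cross. Hence $\nu=\nu'$ and $\lambda=\lambda'$.

For regularity, let $(V_n)$ be a nested basis of neighborhoods of $\lambda$, and let $\lambda_n=\lim_j\lambda_{n,j}$ with $\lambda_{n,j}\in V_n$. We must show that $\lambda_n\to\lambda$. Condition (T1) for the sequences $(\lambda_{n,j})_j$ shows that $(\lambda_n)$ satisfies both hypotheses of Claim \ref{heavy}. In particular $\Sigma(\lambda)\subset\Sigma(\lambda_n)$ for large $n$. When $k\subset\Sigma(\lambda_n)$ we have $\int_kd\lambda_n=\lim_j\int_kd\lambda_{n,j}$. This gives (T2), and it gives (T1) along the indices for which $k\subset\Sigma(\lambda_n)$.

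Consider the other indices. If $k$ is a short arc across a leaf $p$ of $\lambda$ of weight $\pi$, then $p$ has weight $\pi$ in $\lambda_n$. If $k\subset W$ meets $\nu_W$, then a leaf of $\lambda_n$ of weight $\geq\pi$ meets $W$, and Claim \ref{heavy} gives $\int_kd\lambda_n\to\infty$.
\end{proof}

\begin{lemma}\label{connected}
Let $(\theta_n)$ and $(\theta_n')$ be sequences in $\LO$ which converge to $\lambda\in\EL$, and let $V$ be an open neighborhood of $\lambda$. For large $n$, $\theta_n$ and $\theta'_n$ lie in the same component of $V\cap\LO$.
\end{lemma}

\begin{proof}
Let $V_0$ be the set of elements of $V$ with no leaf of infinite weight. Choose a measure $m$ with support $\nu$. The ray $\mu+tm$ tends to $\lambda$, so a tail of it lies in $V_0$. We first join $\theta_n$ to this tail in $V_0$, for large $n$.

It is enough to do so along a subsequence for which $|\theta_n|$ has a Hausdorff limit $L\supset|\lambda|$. Choose train track neighborhoods of $L$ which shrink to $L$ so slowly that the $n$-th one carries $\theta_n$. It also carries $\mu+nm$. Join these two laminations by a segment of weight systems, and let $\xi_n$ be any point of the segment. For a fixed generic arc $k$ and large $n$, the measure of $k$ is a linear function of the weights. So $(\xi_n)$ satisfies (T1) and (T2). By Claim \ref{heavy}, this remains true when all weights greater than $\pi$ are reduced to $\pi$. This reduction is continuous for the tubular topology. The reduced segments are therefore paths, and they lie in $V_0$ for large $n$.

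Thus $\theta_n$ and $\theta'_n$ are joined by a path in $V_0$. To move it into $\LO$, it suffices to know that each $\theta\in V_0$ has arbitrarily small open neighborhoods whose intersection with $\LO$ is non-empty and path connected (compare \cite[\S5]{Du2}). Take Dehn--Thurston coordinates $(m_d,t_d)$, where $m_d\geq0$ and $(0,t)\sim(0,-t)$, for a pants decomposition containing $P(\theta)$. A basis at $\theta$ is given by products of discs, for the curves $d\not\subset P(\theta)$, and of the sets $\{m_p<\eps,\ |t_p|>\pi-\eps\}$, for $p\subset P(\theta)$. By Claim \ref{heavy}, intersecting such a product with $\LO$ only removes the slit $\{m_p=0,\ |t_p|\geq\pi\}$ from each factor of the second kind. The factor stays path connected.
\end{proof}

\subsection{Hyperbolic $3$-manifolds}

A compact core $K\subset\IM$ is {\em standard} if its complement is a collar $\partial K\times(0,\infty)$. A basis of open neighborhoods of $\sigma\in\HM$ is given by the sets $U(K,\eta)$ of classes having a representative $\eta$-close to $\sigma$ in $C^2(K)$. Convergent sequences have representatives which converge smoothly on compact sets.

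The closure of $U(K,\eta)$ lies in $U(K,2\eta)$. Indeed, suppose that $\tau_n\to\tau$ smoothly and that $\phi_n^*\tau_n$ is $\eta$-close to $\sigma$ on $K$, with $\phi_n$ isotopic to the identity. Then $\phi_n(K)$ carries loops of bounded length representing a fixed generating set, so it stays in a compact set, on which $\tau_n-\tau$ tends to $0$. Hence the closed neighborhoods of $\sigma$ form a basis.

Given metrics $\sigma_n$, we write $\rho_n$ for associated representations, $s_n$ for the path metric of $\partial N(\sigma_n)$, and $\lambda_n=(\mu_n,\nu_n)=\hat b(\sigma_n)$. The surface $\partial N(\sigma_n)$ is identified with $\Sigma(\lambda_n)$ by following normal rays until they have left a standard core. A {\em meridian} is the boundary of an essential disc. A multi-curve $P$ is {\em pared} if its neighborhood and the tori make $M$ a pared manifold. Parabolic loci are pared, and by Thurston's hyperbolization theorem every pared multi-curve is the parabolic locus of a geometrically finite metric. Let $\MP\subset\GF$ be the set of metrics with no rank one cusp.

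\begin{theorem}[\cite{BO,Le1,Le3,Le4,DS,Du2}]\label{gf}
The map $b:\GF\to\PM$ is a homeomorphism for the tubular topology.
\end{theorem}

By invariance of domain, the bending measures of the metrics in $\GF$ with parabolic locus $P$ form an open subset of $\ML(\partial M\setminus P)$. In particular $b:\MP\to\LO$ is an open embedding. We also recall that $\MP$ is dense in $\GF$ (see \cite[\S5]{Du2}).

\begin{theorem}[Ahlfors--Bers, \cite{Bo1,Ca1,BCM,Bw2}]\label{elt}
A metric is determined up to isotopy by its parabolic locus $P$, its ending laminations $\nu$, and its conformal structure at infinity on $\Sigma=\partial M\setminus(P\cup S(\nu))$. If $(P,\nu)$ occurs, then every point of the Teichm\"uller space $\mathcal T(\Sigma)$ occurs with it, and the representation depends holomorphically on this point. An ending lamination $\nu_W$ is not contained in a Hausdorff limit of meridians lying in $W$.
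\end{theorem}

We will use three known estimates on the bending.

\begin{lemma}\label{bend}
\begin{enumerate}[1)]
\item A geodesic arc of $\partial\tilde N(\sigma)$ with length $\ell$ and bending $\alpha<\pi$ has endpoints at distance at least $\ell\cos(\alpha/2)$ in $\Hp^3$.
\item A simple closed geodesic $d\subset\partial N(\sigma)$ with small bending $\eps$ satisfies $\ell_s(d)\leq C_\eps(\ell_\rho(d)+A_\eps)$, where $C_\eps\to1$ and $A_\eps\to0$ as $\eps\to0$.
\item The lengths $\ell_{s_n}(\mu_n)$ are bounded if $(\rho_n)$ converges, or if there is $\eta>0$ such that all meridians on all the $\partial N(\sigma_n)$ have bending at least $2\pi+\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1), take the plane orthogonal to the arc at the point where half of its curvature has been used, choosing an intermediate direction if this point is a corner. The distance to a plane is convex, so it increases at rate at least $\cos(\alpha/2)$ along both halves of the arc. Statement 2) is \cite[Lemme A.1]{Le1}.

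For 3), by \cite{BC} it suffices to bound from below the injectivity radius of the domain of discontinuity. If this fails, there are meridians whose lifts are the cores of round annuli of modulus tending to $\infty$. The middle circles have length at most $2\pi+o(1)$ in the Thurston metric, and this length bounds the bending. So the second hypothesis cannot hold. If $(\rho_n)$ converges, an orbit is the vertex set of a connected graph with bounded edges which accumulates on both sides of the annulus. Seen from an orbit point near the plane spanning the middle circle, the limit set is concentrated near two points. This is impossible because the limit group is not elementary.
\end{proof}

\subsection{The laminations of a hyperbolic metric}

\begin{prop}\label{necessary}
For every $\sigma\in\HM$ we have $\hat b(\sigma)\in\EP$.
\end{prop}

\begin{proof}
Write $\lambda=\hat b(\sigma)$, $P=P(\lambda)$ and $\Sigma=\Sigma(\lambda)$. Choose $m$ with support $\nu$ and set $\theta_t=\mu+\pi\partial S(\nu)+tm$. Suppose that no $\theta_t$ lies in $\PM$. Then there are essential annuli $E_j$ with $i(\theta_1,\partial E_j)\to0$, or essential discs $E_j$ with $i(\theta_j,\partial E_j)\leq2\pi$. In both cases $i(m,\partial E_j)\to0$. The annuli eventually miss $P$, and the discs meet it at most twice. After extraction we are in one of two cases.

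{\em Case 1: $\partial E_j$ does not cross $\nu$.} We argue as in \cite{BO}. The boundary of a disc is represented on $\partial\tilde N(\sigma)$ by an embedded closed geodesic, with an ideal vertex for each crossing of $P$. The Gauss--Bonnet formula for a cone on this curve gives $i(\mu,\partial E_j)>2\pi$, a contradiction.

Let $E_j$ be an annulus. As $P$ is pared, one boundary curve is a non-peripheral curve of $\Sigma$. Its length is bounded below and its bending tends to $0$, so it is $o(1)$-close to a closed geodesic of $\sigma$. The other boundary curve is then not parabolic, and the same applies to it. So the two lines bounding a lift of $E_j$ are $o(1)$-close in $\Hp^3$. Simple closed geodesics stay in a compact part of $\partial N(\sigma)$, and $N(\sigma)$ has interior. The two lines are therefore close in $\partial\tilde N(\sigma)$, hence equal, and $E_j$ is inessential.

{\em Case 2: a component $a_j$ of $\partial E_j\setminus P$ crosses $\nu_W$.} No limit of the $a_j$ crosses $\nu_W$, so they accumulate on $\nu_W$.

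Suppose that $W$ is compressible. We claim that $W$ contains a meridian meeting $a_j$ at most four times. If $E_j$ is a disc missing $P$, take $a_j$. If it is a disc crossing $P$ once, at $p$, take the boundary of a neighborhood of $\partial E_j\cup p$. Otherwise $E_j$ is an annulus or a rectangle with two opposite sides $a_j$ and $a'_j$. Take a compressing disc for $W$ which meets $E_j$ minimally. All arcs of intersection run from $a_j$ to $a'_j$. If there is one, surger $E_j$ along an outermost half-disc. The result is an essential disc, disjoint from $E_j$, whose boundary lies in $W$ except for at most one crossing of $P$. One of the first two constructions applies to it, and the claim follows. A limit of these meridians cannot cross $\nu_W$, so it contains $\nu_W$. This contradicts Theorem \ref{elt}.

So $W$ is incompressible, and $E_j$ is a proper homotopy from $a_j$ to another curve or arc $a'_j$. By \cite{Bo1}, in the cover associated with $W$, the non-cuspidal part of the geodesic representative of $a_j$ exits the end whose ending lamination is $\nu_W$. Hence $a'_j$ is not parabolic. Nor does it lie in $\Sigma$, for its bending would tend to $0$ and its geodesic representative would meet a fixed compact set. So $a'_j$ crosses $\nu$, and all of the above applies to it. A lift of the common geodesic representative enters a single lift of a neighborhood of a degenerate end. Both sides of the corresponding lift of $E_j$ then lie in the lift of $W$ which faces it. Thus $E_j$ is inessential, a contradiction.
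\end{proof}

\section{Convergence of representations}

We say that simple closed curves $c_n$ {\em approach} a minimal lamination $E$ if either $c_n=E$, or $c_n\subset S(E)$ and every Hausdorff limit of $(c_n)$ contains $E$. The first criterion below is \cite[Theorem 3.3]{Le4} (see also \cite{Le2}), applied to the union of the Hausdorff limits of the curves.

\begin{theorem}\label{criterion}
Let $\theta\in\PM$ and let $\rho_n$ be associated with metrics on $\IM$. Assume that each component of $|\theta|$ is approached by curves $c_n$ such that $\ell_{\rho_n}(c_n)/\ell_{s_0}(c_n)$ is bounded. Then a subsequence of $(\rho_n)$ converges up to conjugacy.
\end{theorem}

\begin{theorem}[Namazi--Souto]\label{ns}
Let $\lambda\in\EP$ and let $\rho_n\to\rho$ be discrete and faithful, with $P(\lambda)$ parabolic for $\rho$. Assume that $\nu_W$ is approached by curves $c_n$ with
\begin{equation}\label{zero}
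\ell_{\rho_n}(c_n)/\ell_{s_0}(c_n)\longrightarrow0 .
\end{equation}
Then the homotopy equivalence from $M$ to a standard relative compact core of $\Hp^3/\rho(\pi_1(M))$ can be deformed near $W$ so that it maps $W$ homeomorphically onto a side facing a degenerate end, and maps $\nu_W$ to its ending lamination. In particular $\rho$ is not Fuchsian.
\end{theorem}

Indeed, by the nearly straight train track argument, (\ref{zero}) implies that $\nu_W$ is not realized by $\rho$ (see \cite{NS}). The conclusion is then \cite[Theorem 1.4]{NS}, which requires that $P(\lambda)$ be pared and that $\nu_W$ lie in no Hausdorff limit of meridians of $W$. Both conditions can be read on the geometrically finite metric with bending lamination $\mu+\pi\partial S(\nu)+m$. Its parabolic locus is $P(\lambda)$. The boundary of its convex core maps geodesically every lamination in $W$ containing $\nu_W$, so curves close to such a lamination are not meridians.

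\subsection{The metrics on the boundary}

In this subsection $\sigma_n\in\HM$, and $(\rho_n)$ converges to a non-Fuchsian representation $\rho$. After extraction, the convex hulls $\tilde N(\sigma_n)$ converge to a convex set $C\supset\tilde N(\rho)$. The two lemmas below are variants of results in \cite[\S4]{Le4}.

\begin{lemma}\label{boundary}
Let $P$ be a multi-curve containing no meridian, and let $\Sigma$ be a union of components of $\partial M\setminus P$, each with non-abelian image in $\pi_1(M)$. Assume that $\Sigma\subset\Sigma(\lambda_n)$ and that $(s_n)$ converges on $\Sigma$ to a complete metric $s$ of finite area. Then, after extraction:
\begin{enumerate}[1)]
\item the inclusions $\Sigma\to\partial N(\sigma_n)$ converge to an isometry $f$ from $(\Sigma,s)$ onto a union of components of $\partial N(\rho)$;
\item on generic arcs in $\Sigma$, $(\lambda_n)$ converges to the bending measure of $f$;
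\item $\liminf\int_kd\lambda_n\geq\pi$ if $k$ crosses a curve $p\subset P$ which has $\Sigma$ on both sides.
\end{enumerate}
\end{lemma}

The topological hypotheses hold whenever $P$ is pared.

\begin{proof}
Let $\tilde f_n$ be the equivariant lifts of the inclusions. For a fixed $x$, the point $\tilde f_n(x)$ is moved a bounded amount by fixed generators of a non-elementary group, so it stays bounded. Hence a subsequence converges to a pleated surface $f$ of finite area which sends cusps to cusps \cite[\S5.2]{CEG}. Its image lies in $N(\rho)$ and its lift lies in $\partial C$. So $f$ is a locally isometric covering of some components of $\partial N(\rho)$.

Radial projection from an interior point of $C$ shows that, in a bounded region, points of $\partial\tilde N(\sigma_n)$ which are close in $\Hp^3$ are close in the path metric, uniformly in $n$. If $f(x)=f(y)$, the $s_n$-distance from $x$ to $y$ therefore tends to $0$, and $x=y$. This proves 1). When convex pleated surfaces converge to a convex pleated surface, their bending measures converge \cite{Le3}. With Note \ref{curves}, this gives 2).

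For 3) we may assume that $p$ is not a cusp of $\sigma_n$. Let $e$ be a closed curve which crosses $p$ and no other curve of $P$. On $\Sigma$, its $s_n$-geodesic converges to geodesics going out the cusps. Each passage through the collar of $p$ has length tending to $\infty$, while the endpoints of its lift stay bounded in $\Hp^3$. By Lemma \ref{bend}, its bending is at least $\pi-o(1)$. We conclude by Note \ref{curves}.
\end{proof}

\begin{lemma}\label{metrics}
Assume that $\lambda_n\to\lambda\in\EL$ and that $\partial S(\nu)$ is parabolic for $\rho$. Then a subsequence of $(s_n)$ converges on $\Sigma=\Sigma(\lambda)$ to a complete metric of finite area. In particular $P(\lambda)$ is parabolic for $\rho$.
\end{lemma}

\begin{proof}
For a small $\eps$, choose a pants decomposition $R$ of $\Sigma$, including its frontier and the closed leaves of $\mu$, with $i(\mu,R)\leq\eps$ \cite[Lemma 4.1]{Le4}. By Lemma \ref{bend}, the curves of $R$ have bounded $s_n$-length. Their bending is less than $2\pi$, so none is a meridian and the pants are incompressible. Choose a base point in the thick part of each pair of pants. As in the previous proof, each fixed lift of a base point stays bounded in $\Hp^3$.

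Let $d\subset R$ be an interior curve, and let $w\in[0,\pi)$ be its weight in $\mu$. Let $e$ be a simple curve which crosses $d$ minimally and misses the rest of $R$. Twisting $e$ about $d$, we can arrange that $i(\mu,e)\leq(w+C_0\eps)\,i(d,e)$, with $C_0$ universal. We take $\eps$ so small that $w+C_0\eps<\pi$. The $s_n$-geodesic $e$ passes within bounded distance of the base points of the pants adjacent to $d$. Cut it there into $i(d,e)$ arcs. The bending of one of them is bounded above by a constant less than $\pi$, so this arc has bounded length by Lemma \ref{bend}. Thus fixed lifts of base points on the two sides of a lift of $d$ stay at bounded distance on the surface. This bounds $\ell_{s_n}(d)$ from below and bounds the twist about $d$.

Let $p$ be a frontier curve of $\Sigma$. Since $i(\lambda_n,p)\to0$, we have $\ell_{s_n}(p)\to\ell_\rho(p)$. Suppose that this limit is positive. Then $p$ is a leaf of weight $\pi$, and its lifts are uniform quasi-geodesics of $\Hp^3$. The base points on the two sides of a lift stay at bounded distance from it on the surface, and from each other in $\Hp^3$. So the twist about $p$ is bounded. After extraction, $(s_n)$ converges on the union of $\Sigma$ and of all such curves $p$. By Lemma \ref{boundary}, $(\lambda_n)$ converges there to the bending measure of $N(\rho)$. The atoms of this measure are less than $\pi$, because $\rho$ is not Fuchsian. This contradicts (T1).
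\end{proof}

\subsection{The limit metric}

\begin{prop}\label{limit}
Let $\lambda\in\EP\cup\LO$, $P=P(\lambda)$ and $\Sigma=\Sigma(\lambda)$. Let $\sigma_n\in\HM$, and assume that $\rho_n\to\rho$, that $\rho$ is not Fuchsian, and that $P$ is parabolic for $\rho$. Assume also that $(s_n)$ converges on $\Sigma\subset\Sigma(\lambda_n)$ to a complete metric $s$ of finite area, and that each component of $\nu$ is approached by curves satisfying (\ref{zero}). Then, after extraction, $(\rho_n)$ converges strongly, and $\rho$ is associated with a metric on $\IM$ which has parabolic locus $P$, ending laminations $\nu$, boundary metric $s$ and bending measure $\lim\lambda_n|_\Sigma$.
\end{prop}

\begin{proof}
Let $M'$ be a standard relative compact core of $M_\rho=\Hp^3/\rho(\pi_1(M))$. Lemma \ref{boundary} and Theorem \ref{ns} give a homotopy equivalence $g:M\to M'$ which sends $P$ and the tori to the parabolic locus, and sends each component of $\partial M\setminus P$ homeomorphically to a side of $M'$.

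Distinct components go to distinct sides. For components of $\Sigma$, which go to geometrically finite sides, this is Lemma \ref{boundary}. Suppose that two components $W,W'$ of $S(\nu)$ go to the same side. Close up long leaf segments of its ending lamination by short transversals. We get simple curves in $W$ and $W'$ which are homotopic and non-trivial in $M$, and whose intersection numbers with any given measure on $\nu$ tend to $0$. By the annulus theorem this contradicts b).

Since $\chi(\partial M)=\chi(\partial M')$, every side of $M'$ is reached. The annuli about $P$ and the tori then correspond bijectively to the components of the parabolic locus of $M'$, and we may take $g$ to be a homeomorphism on the whole boundary. By \cite[Theorem 13.6]{He}, $g$ is homotopic relative to the boundary to a homeomorphism. Pulling back the metric of $M_\rho$ gives the required metric.

Let $G\supset\rho(\pi_1(M))$ be a geometric limit. We claim that the index is finite. If $\Sigma=\emptyset$, this follows from the covering theorem \cite{Ca2}, as $\Hp^3/G$ has infinite volume. If $\Sigma\neq\emptyset$, we have seen that $\partial\tilde N(\rho)\subset\partial C$, so that $C=\tilde N(\rho)$. Then $G$ acts discretely on $\partial\tilde N(\rho)$, and $\partial N(\rho)$ has finite area. This proves the claim. Now let $\gamma=\lim\rho_n(h_n)\in G$, and write $\gamma^r=\rho(h)$ with $r\geq1$. Then $h_n^r=h$ for large $n$. Roots are unique in $\pi_1(M)$, so $(h_n)$ is eventually constant and $\gamma\in\rho(\pi_1(M))$.
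\end{proof}

\subsection{The image of the bending map}

\begin{prop}\label{bijection}
The map $\hat b:\HM\to\EP$ is a bijection. Moreover, the representation of any $\sigma\in\HM$ is a strong limit of representations of geometrically finite metrics with the same parabolic locus.
\end{prop}

\begin{proof}
Let $\lambda\in\EP$, $P=P(\lambda)$ and $\Sigma=\Sigma(\lambda)$. By Theorem \ref{gf} we may assume that $\nu\neq\emptyset$. Choose $m$ so that $\theta_t=\mu+\pi\partial S(\nu)+tm$ lies in $\PM$ for $t=1$, hence for all $t\geq1$. By the openness noted after Theorem \ref{gf}, we stay in $\PM$ when the part of $\theta_1$ off $P$ is multiplied by a factor slightly less than $1$. So there is $\eta>0$ such that $i(\theta_1,d)\geq2\pi+\eta$ for all meridians $d$ disjoint from $P$.

{\em Existence.} Let $\sigma_n=b^{-1}(\theta_n)$. By Lemma \ref{bend}, $\ell_{s_n}(\mu)+n\ell_{s_n}(m)$ is bounded. Approximating each component of $\theta_1$ by weighted simple closed curves, we get the hypothesis of Theorem \ref{criterion}, and we get (\ref{zero}) for the components of $\nu$. So a subsequence of $(\rho_n)$ converges, and the limit is not Fuchsian by Theorem \ref{ns}. Since $\theta_n\to\lambda$, Lemma \ref{metrics} and Proposition \ref{limit} show that this limit is strong and is associated with a metric $\sigma$ such that $\hat b(\sigma)=\lambda$.

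It remains to prove uniqueness, which also gives the last assertion. We follow the scheme of \cite{DS,Du1}. By Theorem \ref{elt}, the metrics with parabolic locus $P$ and ending laminations $\nu$ are parametrized by $\mathcal T(\Sigma)$. Let $b_\infty:\mathcal T(\Sigma)\to\ML(\Sigma)$ give their bending measures, and let $F$ be the fibre over $\mu|_\Sigma$.

{\em Approximation by injective maps.} Choose pants decompositions $P_n$ of $S(\nu)$ which, suitably weighted, converge to $m$. The doubly incompressible laminations, whose intersection numbers with essential discs and annuli are bounded below, form an open set \cite[Lemma 4.1]{Le2}. So $P\cup P_n$ is pared for large $n$. Let $b_n(X)\in\ML(\Sigma)$ be the bending measure of the geometrically finite metric with parabolic locus $P\cup P_n$ and conformal structure $X$ on $\Sigma$.

Let $X_n\to X$, and consider the corresponding metrics. By \cite{Ca3}, their boundary metrics stay in a compact subset of $\mathcal T(\Sigma)$. So Theorems \ref{criterion} and \ref{ns} and Proposition \ref{limit} apply to every subsequence. The conformal structure is obtained by grafting the boundary metric along the bending measure, and grafting is continuous. The limit metric therefore has conformal structure $X$, and $b_n(X_n)\to b_\infty(X)$. Thus $b_\infty$ is continuous and $b_n\to b_\infty$ uniformly on compact sets. On a given compact set and for large $n$ no metric is Fuchsian, so $b_n$ is continuous and injective there by Theorem \ref{gf}.

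{\em The fibre is compact and analytic.} The existence argument applies equally to a sequence of metrics in $\hat b^{-1}(\lambda)$, since an ending lamination is approached by curves of bounded length. It gives a subsequence whose boundary metrics converge. By grafting, the conformal structures converge too, so $F$ is compact. Complete $|\mu|\cap\Sigma$ to a maximal lamination of $\Sigma$. Near a point of $F$, the shear-bend cocycle along this lamination is holomorphic in $X$ \cite{Bo2}, and $F$ is the set where its imaginary part is $\mu$ (see \cite{DS,Du2}). So $F$ is real analytic.

{\em The fibre is a point.} Let $O$ be a relatively compact open neighborhood of $F$ which retracts onto $F$. Let $B\subset\ML(\Sigma)$ be an open ball about $\mu|_\Sigma$ whose closure misses $b_\infty(\partial O)$. For large $n$ we have $b_n(F)\subset B$ and $b_n(\partial O)\cap B=\emptyset$. Invariance of domain gives $B\subset b_n(O)$. So $F$ lies in an open cell contained in $O$, and $F$ is contractible. A compact real analytic set has a non-zero fundamental class modulo $2$ \cite{BH}. Hence $F$ is a point.
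\end{proof}

\section{Degenerate ends}

\subsection{An auxiliary manifold}

Fix $\sigma\in\HM$, set $\lambda=\hat b(\sigma)$, and let $S$ be a component of $\partial M$. Canary \cite[\S5]{Ca1} constructs a finite branched cover of $\IM$ which has pinched negative curvature and incompressible boundary, and to which the complement of a large standard core $K$ lifts isometrically. Let $Y$ be its cover associated with a lift of $S$. Then $Y=Y^-\cup(S\times[0,\infty))$, where $S\times[0,\infty)$ is isometric to the corresponding component of $\IM\setminus\mathrm{int}\,K$. The inclusion of $S$ in $Y^-$ is a homotopy equivalence, and the projection $Y\to\IM$ is Lipschitz.

For $\tau$ close to $\sigma$, keep the metric of $Y^-$, use $\tau$ on $S\times[1,\infty)$, and interpolate on $S\times[0,1]$. We get a complete manifold $Y_\tau$ with fundamental group $\Gamma=\pi_1(S)$, with curvature in a fixed interval $[-a_1^2,-a^2]$, $a>0$, and with a uniformly Lipschitz projection to $(\IM,\tau)$. Bounds in this section may depend on these data, but not on $\tau$.

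A {\em simplicial surface} is a map from $S$, or from a cusped subsurface, to such a manifold which is homotopic to the inclusion, sends the edges of a triangulation to geodesics, and sends its faces to geodesic cones. Each vertex is ideal or is an interior point of a geodesic formed by edges. We use the following standard facts \cite{Bo1,Ca1}. The induced metric has curvature at most $-a^2$ and bounded area. Its $\eps$-thick part is covered by a bounded number of unit discs, and each $\eps$-thick point is the base point of two non-commuting loops of bounded length, the bounds depending on $\eps$. Thin parts are mapped to thin parts and, by the Margulis lemma, thick parts to thick parts, with a change of constant.

We first need a form of the density theorem which takes isotopy classes into account.

\begin{lemma}\label{dense}
The set $\MP$ is dense in $\HM$.
\end{lemma}

\begin{proof}
It suffices to approximate $\sigma$ by elements of $\GF$. Proposition \ref{bijection} gives geometrically finite manifolds $M_n$ with parabolic locus $P=P(\lambda)$, and almost isometric embeddings $u_n$ of larger and larger standard cores of $\sigma$ as compact cores of $M_n$. We show that $u_n(K)$ is standard. The $u_n$ then extend to diffeomorphisms, and the pulled back metrics tend to $\sigma$.

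In each component of $\partial M\setminus P$, fix a simple closed curve or simple proper arc which has a geodesic representative in $\sigma$. Take $K$ so large that its interior meets all these geodesics.

Let $E$ be the closure of a component of $M_n\setminus u_n(K)$, other than a rank two cusp. It lies between $u_n(S)$ and a component $S'$ of $\partial M$. Both inclusions in $E$ induce isomorphisms on homology, hence on all lower central quotients of the fundamental groups \cite{St}. Conjugacy classes in a surface group are separated by finite $p$-groups \cite{Pa}. So both surfaces are incompressible in $E$, and curves of $S'$ which are homotopic in $E$ are homotopic in $S'$.

Form $Y_n=Y^-\cup E$ with an interpolated metric as above. We have $\pi_1(Y_n)=\pi_1(E)$. For each component $F$ of $S'\setminus P$, take a simplicial surface $F\to Y_n$ which maps the chosen curve or arc geodesically. This geodesic meets $Y^-\cup u_n(S\times[0,1])$, for otherwise it would be a geodesic of $M_n$ missing $u_n(K)$. No non-peripheral simple curve of $F$ is homotopic into a cusp of $E$. So the surface, with its own cusps removed, does not go deep into the cusps of $E$, and it has bounded diameter modulo thin parts. The limit has no new cusp, so the Margulis tubes which meet a fixed compact set lie in a fixed compact set. By induction on the bounded number of thick and thin pieces, the truncated surface lies in $Y^-\cup u_n(S\times[0,h])$, with $h$ independent of $n$.

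Join these surfaces by horospherical annuli, increasing $h$ if necessary. We get a map of $S'$ into this set which is homotopic to the inclusion. So $\pi_1(S')$ is conjugate into $\pi_1(S)$ in $\pi_1(E)$, and $E$ is a product \cite[Lemma 5.1]{Wa}.
\end{proof}

For the rest of this section, $W\subset S$ is a component of $S(\nu)$, $Q$ is its frontier, and $\beta=\beta_W$. The components of $S\setminus Q$ are called {\em pieces}. The stabilizers in $\Gamma$ of two distinct lifts of pieces meet in the trivial group or in the cyclic group of a lift of a curve of $Q$. For $\tau\in\MP$ near $\sigma$, the multi-curve $Q$ is represented in $Y_\tau$ by closed geodesics $Q^*$, whose lengths tend to $0$ as $\tau\to\sigma$.

A {\em $Q$-surface} is a simplicial surface $S\to Y_\tau$ which maps $Q$ onto $Q^*$. Unless stated otherwise it has one vertex on each curve of $Q$, with a prescribed image, and no other vertex. Let $c$ be a simple closed curve which crosses $Q$. Sliding its crossing points along $Q$ to the vertices turns it into a path of $i(c,Q)$ edges of such a triangulation, each edge being an essential arc of a piece. We call the corresponding $Q$-surface {\em adapted} to $c$.

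\subsection{Continuity of the bending map}

Let $\sigma_n\in\MP$ converge to $\sigma$, and write $Y_n=Y_{\sigma_n}$. By \cite{Bw1} the limit sets converge. Hence $N(\sigma_n)$ converges to $N(\sigma)$ on compact sets.

\begin{lemma}\label{intersection}
There are curves $\gamma_j$ approaching $\nu_W$ and a constant $C$ such that, for each $j$ and all sufficiently large $n$,
$$i(\lambda_n,\gamma_j)\leq C\,(i(\lambda_n,\beta)+1).$$
\end{lemma}

\begin{proof}
Take simplicial surfaces $W\to Y$ which exit the degenerate end \cite{Ca1}. On each, choose a non-peripheral simple loop $\gamma_j$ of bounded length through a thick point. These curves approach $\nu_W$. After a perturbation, $\gamma_j$ is the core of an embedded solid torus $V_j$ which is uniformly bilipschitz to a fixed $S^1\times D^2$ and lies in the $\eps$-thick part, for a fixed $\eps$. Given $R$, for large $j$ every loop within distance $R$ of $V_j$ is homotopic into $W$. From now on $j$ is large, and $n$ is large in terms of $j$.

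Fix $r\geq 3$ such that $K\cup(S\times[0,1])$ lies within distance $r-2$ of $N(\sigma_n)$. Let $S_n$ be the component facing $S$ of the boundary of the $r$-neighborhood of $N(\sigma_n)$. Then $V_j$ lies between $S\times\{1\}$ and $S_n$, at distance more than $1$ from $S_n$. We will prove that every simple closed curve $c$ satisfies
\begin{equation}\label{link}
i(c,\gamma_j)\leq C\,\big(i(c,\beta)+\ell_{s_n}(c)+i(c,\lambda_n)\big).
\end{equation}
This extends by continuity to measured laminations. Taking $c=\lambda_n$ and using Lemma \ref{bend} gives the result. In proving (\ref{link}) we may assume that $i(c,\beta)\geq1$.

{\em A surface which avoids $V_j$.} By a fixed homotopy of $S\times\{1\}$, push $Q$ deep into the cusps of $\sigma$. Then push it onto $Q^*$ inside the $\eps/2$-thin part of $Y_n$. This homotopy misses $V_j$. We can arrange that the resulting map $f_0$ sends the edges of a fixed triangulation of $W$ to broken geodesics with boundedly many segments.

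If $c$ crosses $Q$, let $f$ agree with $f_0$ on $W$ and with a $Q$-surface adapted to $c$ on the other pieces. Otherwise let $f=f_0$. Then $f$ misses $V_j$. Indeed, a point of a piece $Z\neq W$ mapped into $V_j$ would be thick and far from $Q$. It would be the base point of two non-commuting loops of bounded length in $Z$, and these would generate a group conjugate into $\pi_1(W)$.

{\em A lower bound for an area.} Deform $f$ to $f_0$ relative to $W$, then to $S\times\{1\}$, then to $S_n$. This gives a homotopy $H:S\times[0,1]\to Y_n$. The first stage has degree $0$ over $V_j$, since otherwise a power of $\gamma_j$ would be homotopic into a piece $Z\neq W$. The second stage misses $V_j$, and the third has degree $\pm1$.

Deform $H$ in any way relative to the boundary, and consider a generic circle $S^1\times\{z\}\subset V_j$. Some component of its preimage maps to it with non-zero degree. This component is homotopic in $S\times[0,1]$ to a non-zero power of $\gamma_j$, so it meets $c\times[0,1]$ at least $i(c,\gamma_j)$ times. Integrating over $z$, we see that the part of $H(c\times[0,1])$ in $V_j$ has area at least $C^{-1}i(c,\gamma_j)$, counted with multiplicity.

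{\em An upper bound.} We have $i(c,Q)\leq2i(c,\beta)$. Each component $e$ of $c\cap W$ is homotopic to a path of at most $C\,i(e,\beta)$ edges of the fixed triangulation, preceded and followed by powers of curves of $Q$. The map $f$ sends each such power, and each edge outside $W$, to a single geodesic segment. So $f(c)$ is homotopic within $f(S)$ to a broken geodesic with at most $C\,i(c,\beta)$ segments.

On $S_n$, the curve $c$ has a representative of length at most $C(\ell_{s_n}(c)+i(c,\lambda_n))$. Cut it into arcs of length at most $1$ and straighten them. Neither of these two homotopies meets $V_j$. The two broken geodesics bound an annulus made of one geodesic cone for each segment, and each cone has area at most $\pi/a^2$. As $Y_n$ is aspherical, we may take $H(c\times[0,1])$ to be the union of this annulus and of the two homotopies. This proves (\ref{link}).
\end{proof}

\begin{prop}\label{continuous}
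The map $\hat b$ is continuous.
\end{prop}

\begin{proof}
By Lemmas \ref{regular} and \ref{dense}, it suffices to show that $\lambda_n\to\lambda$, along a subsequence, when $\sigma_n\in\MP$ tends to $\sigma$. Since the convex cores converge, each compact part of $\partial N(\sigma)$ is a limit of subsurfaces of $\partial N(\sigma_n)$. Their normal rays stay close until they have left $K$ for good, so the identifications with subsurfaces of $\partial M$ agree. Thus $(s_n)$ converges on $\Sigma(\lambda)$ to the boundary metric of $\sigma$. Lemma \ref{boundary} gives (T2), and it gives (T1) at the leaves of weight $\pi$.

It remains to check (T1) along $\nu_W$. Put $t_n=i(\lambda_n,\beta)+1$. A geodesic through a given compact subset of $W$ meets $\beta$ within bounded distance. So a subsequence of $(\lambda_n/t_n)$ converges in $W$ to a locally finite transverse measure $\alpha$. By Lemma \ref{intersection}, $i(\alpha,\gamma_j)\leq C$ for all $j$. Hence the support of $\alpha$ does not cross $\nu_W$. The leaves which spiral onto $\nu_W$ carry no mass, by local finiteness. So $\alpha$ is carried by $\nu_W$. If $t_n\to\infty$, then $i(\alpha,\beta)=1$, the support of $\alpha$ is $\nu_W$, and (T1) follows.

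Suppose that $(t_n)$ is bounded. Choose a simple closed curve $d\subset W$ close to $\nu_W$, with $i(\alpha,d)$ and $i(m,d)$ very small, where $m$ has support $\nu$. By Proposition \ref{necessary} and the annulus theorem, $d$ is loxodromic for $\sigma$. By Lemma \ref{bend}, $\ell_{s_n}(d)$ is bounded. Its representative on $\partial N(\sigma_n)$ therefore stays in a compact set and accumulates on $\partial N(\sigma)$. Then $d$ is homotopic in $\partial M$ into $\Sigma(\lambda)$, which is false.
\end{proof}

\subsection{Curves of bounded length}

Let $d_W$ denote the distance between traces in the arc and curve graph of $W$. For Kleinian surface groups the next lemma is due to Minsky \cite{Mi}. We give a proof which is valid in $Y_\tau$.

\begin{lemma}\label{short}
There is a neighborhood $U$ of $\sigma$ with the following property. Let $\tau\in U\cap\MP$, and let $c,c'$ be simple closed curves which meet $W$ essentially and have length at most $L$ in $Y_\tau$.
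\begin{enumerate}[1)]
\item There is a non-peripheral simple closed curve $\gamma\subset W$ with $\ell_{Y_\tau}(\gamma)\leq C(L)$ and $d_W(\gamma,c)\leq C(L)$.
\item If a curve $q\subset Q$ satisfies $\ell_{Y_\tau}(q)\geq\delta$, then $d_W(c,c')\leq C(L,\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Q\neq\emptyset$. For a $Q$-surface $f$, let $\mathcal B(f)$ be the set of non-peripheral simple closed curves in $W$ of length less than $L_0$ on $f$. We choose $L_0$ so that each thick component of $W$ contains one.

Fix $\eps$ so small that a loop of length $L_0$ which meets the $2\eps$-thin part of $Y_\tau$ lies deep in the Margulis thin part. The {\em thick length} of a path is the length of its intersection with the $\eps$-thick part of $Y_\tau$. Points within distance $2$ of this part are $\eps'$-thick, for a uniform $\eps'$. We take $U$ so small that $Q^*$ is far from the $\eps'$-thick part.

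Let $\gamma\in\mathcal B(f)$. The number of times a geodesic of the surface crosses the geodesic $\gamma$ is bounded in terms of its thick length. Indeed, if $f(\gamma)$ is $2\eps$-thick, then two segments of length $\eps/4$ near $\gamma$ cross at most once. Otherwise, between two successive crossings, a lift passes from one component of the thin part of $\tilde Y_\tau$ to another. In particular $\mathcal B(f)$ has bounded $d_W$-diameter.

\begin{claim}\label{overlap}
Let $e_1,e_2\subset\tilde Y_\tau$ be the images of two edges of a $Q$-surface which lie in distinct lifts of pieces. The set of points of $e_1$ within distance $1$ of $e_2$ has bounded thick length.
\end{claim}

\begin{proof}
Let $\Gamma_1,\Gamma_2$ be the stabilizers of the two lifts. The thick points of this set are covered by boundedly many sets $\Gamma_1B_1\cap\Gamma_2B_2$, where $B_1,B_2$ are balls of radius $2$ with $\eps'$-thick centers. If $g_1B_1$ meets $g_2B_2$, then $g_2^{-1}g_1$ takes one of boundedly many values. This value determines the coset $(\Gamma_1\cap\Gamma_2)g_1$. So these points lie in boundedly many $(\Gamma_1\cap\Gamma_2)$-orbits of balls.

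If $\Gamma_1\cap\Gamma_2$ is trivial we are done. Otherwise it preserves a lift $A$ of a curve of $Q^*$, and each orbit lies in a shell $\{R\leq d(\cdot,A)\leq R+4\}$ with $R\geq1$. Along a geodesic, $h=d(\cdot,A)$ satisfies $h''\geq a\tanh(ah)(1-h'^2)$. So a geodesic spends a bounded time in such a shell.
\end{proof}

We now find a $Q$-surface $f_c$ with an edge $e\subset W$ of bounded thick length such that $d_W(e,c)$ is bounded. Any $\gamma\in\mathcal B(f_c)$ then satisfies 1).

Suppose that $k=i(c,Q)>0$, and let $f_c$ be adapted to $c$. Lift the edge path of $c^r$, and close it by a segment of length at most $rL+O(1)$, where $r\to\infty$. We get a polygon in $\tilde Y_\tau$ with $N=rk+1$ sides. Its first $rk$ sides lie in distinct lifts of pieces, and at least half of them lie in lifts of $W$.

By Reshetnyak's theorem \cite{Re}, there is a $1$-Lipschitz map from a convex polygon $\Pi$ in the plane of curvature $-a^2$ which sends the sides of $\Pi$ isometrically onto these sides. The area of $\Pi$ is at most $\pi N/a^2$. The cut locus of $\partial\Pi$ is a tree with at most $2N$ edges, and each edge matches two segments of equal length on distinct sides. Outside a subset of $\partial\Pi$ of length at most $2\pi N/a^2$, the inward normal reaches the cut locus within time $1/2$, so that matched points are at distance at most $1$. The points matched with the closing side have total length at most $rL+O(1)$. By Claim \ref{overlap}, the first $rk$ sides therefore have total thick length at most $CN+rL+O(1)$. Letting $r\to\infty$, we find an arc of $c\cap W$ whose edge has bounded thick length.

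Suppose now that $c\subset W$. Take a simplicial surface which maps $Q\cup c$ geodesically, with $c$ opened into cusps if it is parabolic. On it, choose an essential simple arc $e\subset W$ made of two segments across the collar of a curve of $Q$ and of a thick path of bounded length. Then $i(e,c)$ is bounded. A lift of $e$ joins two axes and passes through a point $y$ which both of their generators move a bounded amount. These displacements decay exponentially along the perpendiculars from $y$ to the axes. The straightening of $e$ stays uniformly close to the union of these perpendiculars and axes. So its $\eps$-thick points lie within bounded distance of $y$. We take for $f_c$ any $Q$-surface having $e$ as an edge. This proves 1).

For 2), the triangulations of $f_c$ and $f_{c'}$ differ by flips away from $Q$. Realize each flip by sliding an extra vertex along an edge, as in \cite{Ca2}. We get a continuous family $f_t$ of $Q$-surfaces, with at most one extra vertex, from $f_c$ to $f_{c'}$. By the area bound, the collar of $q$ in $f_t$ has width bounded in terms of $\delta$. So some $\gamma_t\in\mathcal B(f_t)$ is represented by a loop of length at most $C(\delta)$ based at a fixed point of $q^*$. The injectivity radius at this point is at least $\delta/2$. Hence the number of distinct curves $\gamma_t$ is bounded in terms of $\delta$. For $t'$ near $t$ we have $\gamma_t\in\mathcal B(f_{t'})$, so $d_W(\gamma_t,\gamma_{t'})$ is uniformly bounded. This bounds the distance from $\mathcal B(f_c)$ to $\mathcal B(f_{c'})$, and 2) follows.
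\end{proof}

\section{Upgrading the convergence}

We begin with a local form of properness.

\begin{prop}\label{local}
Let $\sigma\in\HM$ and $\lambda=\hat b(\sigma)$. There is a neighborhood $U_0$ of $\sigma$ with the following property. If $\sigma_n\in U_0\cap\MP$ and $\lambda_n=b(\sigma_n)$ tends to $\theta\in\LO\cup\{\lambda\}$, then a subsequence of $(\sigma_n)$ converges in $\HM$ to a metric $\tau$ with $\hat b(\tau)=\theta$.
\end{prop}

\begin{proof}
Take $U_0=U(K,\eta)$ so small that Lemma \ref{short} applies to every component of $S(\nu)$, and that the associated representations lie, up to conjugacy, in a compact set containing no Fuchsian representation. After extraction, $\rho_n\to\rho$.

Assume that $\theta=\lambda$, and let $W$ be a component of $S(\nu)$. A Bers pants decomposition of $s_n$ contains a curve $c_n$ which meets $W$ essentially. By Lemma \ref{bend} and the collar lemma, $i(\lambda_n,c_n)$ is bounded. By (T1), no Hausdorff limit of $(c_n)$ crosses $\nu_W$. So the traces of the $c_n$ tend to $\nu_W$ in the Gromov boundary of the curve graph of $W$ \cite{Kl}.

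Pushing $c_n$ a bounded distance along the normal rays shows that it has bounded length in $Y_{\sigma_n}$. Apply Lemma \ref{short} to $c_n$ and to a fixed curve $c'$. By 1), $\nu_W$ is approached by curves of bounded $\rho_n$-length, so (\ref{zero}) holds. Since $d_W(c_n,c')\to\infty$, 2) shows that the frontier of $W$ is parabolic for $\rho$.

Lemma \ref{metrics} and Proposition \ref{limit} now apply to $\theta$, whether $\theta=\lambda$ or $\theta\in\LO$. So a subsequence converges strongly, and $M_\rho=\Hp^3/\rho(\pi_1(M))$ is homeomorphic to $\IM$.

It remains to control the isotopy classes. Choose representatives $\sigma_n$ which are $\eta$-close to $\sigma$ on $K$. Let $K'$ be a large standard core of $M_\rho$, and let $u_n:K'\to(\IM,\sigma_n)$ be the almost isometric embeddings. Then $u_n(K')$ is a compact core, and it contains $K$ because $K$ has bounded diameter. Each of its boundary components separates the two ends of a component of $\partial K\times(0,\infty)$, so it maps with degree one to a component of $\partial K$. Since $\chi(\partial K')=\chi(\partial K)$, these maps are homotopy equivalences. The boundary components are therefore isotopic to level surfaces \cite{Wa}. Thus $u_n(K')$ is standard, and $u_n$ extends to a diffeomorphism $M_\rho\to\IM$.

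By the Arzel\`a--Ascoli theorem, a subsequence of the embeddings $u_n^{-1}|_K$ converges in the $C^1$ topology. As $K$ is standard, the $u_n$ eventually lie in a single isotopy class, which does not depend on $K'$. Transporting the metric of $M_\rho$ by this class gives a limit $\tau\in\HM$ of the subsequence. By Proposition \ref{continuous}, $\hat b(\tau)=\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{necessary}, \ref{bijection} and \ref{continuous}, $\hat b$ is a continuous bijection onto $\EP$. We show that its inverse is continuous at $\lambda=\hat b(\sigma)$. Let $U$ be an open neighborhood of $\sigma$ with $\overline U\subset U_0$.

There is an open neighborhood $V$ of $\lambda$ in $\EL$ which misses $b(\partial U\cap\MP)$. Otherwise, by Proposition \ref{local} and the injectivity of $\hat b$, a sequence in $\partial U$ would converge to $\sigma$. Set
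$$A=V\cap b(U\cap\MP).$$
The set $A$ is open in $V\cap\LO$, because $b:\MP\to\LO$ is open. It is also closed there. Indeed, by Proposition \ref{local}, a limit point of $A$ in $V\cap\LO$ is the image of some $\tau\in\overline U\cap\MP$, and $\tau\notin\partial U$ by the choice of $V$.

By Lemma \ref{dense} and continuity, $A$ contains a sequence tending to $\lambda$. By Lemma \ref{connected}, every sequence in $\LO$ tending to $\lambda$ is then eventually in $A$. So $\lambda$ has an open neighborhood $V'$ with $V'\cap\LO\subset A$. The open set $\hat b^{-1}(V')$ meets the dense set $\MP$ only inside $U$, hence it lies in $\overline U$. Such sets $\overline U$ form a basis of neighborhoods of $\sigma$. Thus $\hat b$ is a homeomorphism onto $\EP$, and in particular it is proper.
\end{proof}

\section{The action of $Mod(M)$}

\begin{proof}[Proof of Theorem \ref{mod}]
The homeomorphism $\hat b$ is equivariant, so we may work in $\HM$. In both exceptional cases $M=F\times[0,1]$, where the compact surface $F$ carries a pseudo-Anosov map. For a handlebody of genus $g$, take a torus with $g-1$ holes. The infinite cyclic cover of the hyperbolic mapping torus \cite{Th} is a point of $\HM$ with infinite stabilizer.

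Conversely, suppose that the action is not properly discontinuous. Then there are metrics $\sigma_n$ and pairwise non-isotopic diffeomorphisms $\phi_n$ such that $(\sigma_n)$ and $(\phi_n^*\sigma_n)$ converge smoothly on compact sets. Let $K$ be a standard core. If $\phi_n(K)$ met $K$ for infinitely many $n$, a subsequence of $(\phi_n|_K)$ would converge, and infinitely many $\phi_n$ would be isotopic. So some $\phi_n(K)$ lies in a component $S\times(0,\infty)$ of $\IM\setminus K$. Then $\pi_1(M)$ is a retract of $\pi_1(S)$. If it has infinite index, it is free and $M$ is a handlebody. Otherwise $\pi_1(S)\to\pi_1(M)$ is an isomorphism and $M=S\times[0,1]$ \cite{He}.
\end{proof}

\end{document}
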